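\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}

\title{\bf Near-critical long-range percolation at the upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider long-range percolation on $\Z^d$ with kernel decaying like $\|x-y\|^{-d-\alpha}$. Hutchcroft proved that $\P_{\beta_c}(|K|\ge n)\sim\mathrm{const.}\,(\log n)^{1/4}n^{-1/2}$ when $d=3\alpha<6$. We extend this theorem to both sides of the critical point and to the whole range $d\ge3\alpha$, with no small parameter. We obtain first-order asymptotics for the near-critical volume tail and for the equation of state. In particular, when $d=3\alpha<6$ the density of the infinite cluster and the mean size of a finite cluster satisfy
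\[
\theta(\beta_c+\eps)\sim c_1\,\eps\,(\log 1/\eps)^{1/4}
\qquad\text{and}\qquad
\chi^f(\beta_c\pm\eps)\sim c_2\,\eps^{-1}(\log 1/\eps)^{1/4}
\]
as $\eps\downarrow0$, with the same constant $c_2$ on the two sides. On the rest of the line $d=3\alpha$, including the doubly marginal point $d=6$, $\alpha=2$, we prove the same formulae without logarithms.
\end{abstract}

\section{Introduction}

\textbf{Logarithmic corrections near the critical point.}
A percolation transition is measured by the tail of the cluster volume at criticality, by the density of the infinite cluster at distance $\eps$ above criticality, and by the mean size of a finite cluster at distance $\eps$ on either side. Above the upper critical dimension these should have the branching-process orders $n^{-1/2}$, $\eps$ and $\eps^{-1}$. At the upper critical dimension each should acquire a power of a logarithm. For nearest-neighbour percolation on $\Z^6$ the predicted power is $2/7$ \cite{EGG}, and this remains a conjecture.

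For \emph{long-range} percolation, Hutchcroft \cite{H1,H2,H3} developed a real-space renormalization group (RG) method, building on his analysis of the hierarchical model \cite{Hhier}. The main theorem of \cite{H3} finds the correction $(\log n)^{1/4}$ to the critical volume tail when $d=3\alpha<6$. That theorem concerns the single value $\beta=\beta_c$, and the remaining part $d=3\alpha\ge6$ of the line is posed as a problem in \cite[Section III.1.3]{H3}. In this paper we treat a neighbourhood of $\beta_c$, on the whole line and above it.

\subsection{Definition of the model and statement of main results}

We use the assumptions of \cite{H3}. Fix $\alpha>0$ and a norm $\|\cdot\|$ on $\R^d$ whose unit ball has volume one, and put $B_r=\{x\in\Z^d:\|x\|\le r\}$. Let $J(x,y)=\one(x\ne y)J(\|x-y\|)$, where $J$ is differentiable, decreases to zero, and satisfies
\[
|J'(r)|=(1+\delta_r)r^{-d-\alpha-1},\qquad \delta_r\to0,\qquad \int^\infty|\delta_r|\frac{dr}r<\infty .
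\]
Under $\P_\beta$ the edges $\{x,y\}$ are open independently with probabilities $1-e^{-\beta J(x,y)}$. We write $K_x$ for the cluster of $x$, $K=K_0$, $|J|=\sum_xJ(0,x)$, and $\beta_c$ for the critical point. Define
\[
\theta(\beta)=\P_\beta(|K|=\infty),\qquad
\chi^f(\beta)=\E_\beta\bigl[|K|\one(|K|<\infty)\bigr],\qquad
M_\beta(h)=\E_\beta\bigl[1-e^{-h|K|}\bigr].
\]
The \textbf{magnetization} $M_\beta$ is extended continuously to $h=0$ by $M_\beta(0)=\theta(\beta)$. Below $\beta_c$, the quantity $\chi^f$ is the usual susceptibility.

\medskip\noindent\textbf{Asymptotic notation.}
The constants in $\preceq$, $\asymp$ and $O(\cdot)$ may depend on $d$, $\alpha$, $J$, and on the order of a moment or derivative. Error terms may have either sign, and $f\sim g$ means $f/g\to1$. We always write $\eps=\beta-\beta_c$.

\medskip\noindent\textbf{Main results.} Put
\[
\ell(n)=\begin{cases}(\log n)^{1/4}&\text{if }d=3\alpha<6,\\ 1&\text{otherwise,}\end{cases}
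\qquad\qquad
\Psi(x)=\frac2{\sqrt\pi}\int_0^\infty u\,e^{-(u-x)^2}\,du .
\]

\begin{theorem}[Near-critical cluster volumes]\label{thm:tail}
If $d\ge3\alpha$ then there are constants $\sA,\sB>0$ such that, for each $C<\infty$,
\[
\P_{\beta_c+\eps}(|K|\ge n)\sim \sA\,\frac{\ell(\min\{n,\eps^{-2}\})}{\sqrt n}\,\Psi\bigl(\sB\eps\sqrt n\bigr)
\]
as $n\to\infty$ and $\eps\to0$, uniformly subject to $\eps\sqrt n\ge-C$.
\end{theorem}

The case $\eps=0$, $d=3\alpha<6$ is \cite[Theorem III.1.2]{H3}. The same two constants appear in the next two theorems.

\begin{theorem}[Percolation probability and susceptibility]\label{thm:thetachi}
If $d\ge3\alpha$ then, as $\eps\downarrow0$,
\[
\theta(\beta_c+\eps)\sim2\sA\sB\,\eps\,\ell(\eps^{-2})
\qquad\text{and}\qquad
\chi^f(\beta_c-\eps)\sim\chi^f(\beta_c+\eps)\sim\frac{\sA}{2\sB}\,\frac{\ell(\eps^{-2})}{\eps}.
\]
\end{theorem}

\begin{theorem}[The equation of state]\label{thm:eos}
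If $d\ge3\alpha$ then
\[
M_{\beta_c+\eps}(h)\sim\sA\,\ell\Bigl(\frac1{\eps^2+h}\Bigr)\Bigl(\sB\eps+\sqrt{\sB^2\eps^2+h}\Bigr)
\]
uniformly as $(\eps,h)\to(0,0)$ with $h>0$, or with $h=0<\eps$.
\end{theorem}

\begin{remark}
Eliminating the constants gives the universal amplitude relation
\[
\theta(\beta_c+\eps)\,\chi^f(\beta_c\pm\eps)\sim\pi\eps^{-2}\,\P_{\beta_c}(|K|\ge\eps^{-2})^2 .
\]
\end{remark}

\begin{remark}[Earlier work]
For $d=3\alpha<6$, the scaling relations of \cite{H2} connect various subcritical quantities but do not compute the susceptibility. The power $1/4$ is consistent with one-loop field theory \cite{TG}. For $d=3\alpha\ge6$, mean-field exponents were known for sufficiently spread-out kernels through the lace expansion \cite{HHS,CS} and the triangle condition \cite{AN,BA}. For general kernels the critical tail was known up to an unidentified slowly varying factor \cite{H1,H3}. For $d>3\alpha$, the case $\eps=0$ of Theorem \ref{thm:tail} is in \cite{H1}.

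For high-dimensional finite-range percolation, first-order asymptotics of the subcritical susceptibility are due to Blanc-Renaudie and Nachmias; see \cite{BR} for a refinement, and \cite{GHL} for recent supercritical work. We know of no earlier first-order asymptotics for $\chi^f$ above $\beta_c$ in the regimes treated here.
\end{remark}

\begin{remark}
We do not treat the subcritical large-deviation range $\eps\sqrt n\to-\infty$. We also prove nothing when $d<3\alpha$. In particular, the conjectured power $2/7$ for $d=6$, $\alpha>2$ is not addressed.
\end{remark}

\subsection{The RG framework and the results we use}

As in \cite{H1}, let $\P_{\beta,r}$ be the model with the \textbf{cut-off kernel} $J_r(x,y)=\one(0<\|x-y\|\le r)\int_{\|x-y\|}^r|J'(s)|\,ds$. It has finite range and is subcritical at $\beta_c$. Define
\[
\chi=\E_{\beta,r}|K|,\qquad S=\E_{\beta,r}|K|^2,\qquad \zeta=\frac S\chi,\qquad V=\frac S{\chi^3},\qquad W=\frac{\partial_\beta\chi}{\chi^2}.
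\]
The ratio $V$ is the \textbf{vertex factor} of \cite{H3}, and $V\le1$ by the tree-graph inequality \cite{AN}. Note that $\zeta=V\chi^2$. \emph{A subscript $r$ on one of these five symbols means that it is evaluated at $(\beta_c,r)$.} Otherwise we write, for example, $\chi(\beta,r)$. Apart from classical inequalities, our only input is the following.

\begin{theorem}[Hutchcroft]\label{thm:input}
Let $d\ge3\alpha$. As $r\to\infty$:
\begin{enumerate}
\item[(i)] $\chi_r\sim(\alpha/\beta_c)r^\alpha$, $\partial_r\chi_r\sim\beta_cr^{-\alpha-1}\chi_r^2$, and $V_r$ is slowly varying.
\item[(ii)] If $d=3\alpha<6$ then $V_r\sim c(\log r)^{-1/2}$ for some $c>0$, and $\E_{\beta_c,r}\sum_{y\in K}\|y\|\preceq r\chi_r$.
\item[(iii)] $W_r\succeq V_r$.
\end{enumerate}
\end{theorem}

Part (i) is proved in \cite{H1}, using the hydrodynamic condition \cite[Theorem III.1.11]{H3} when $d=3\alpha$; see \cite[Sections III.1.3 and III.6.1]{H3}. Part (ii) is \cite[Proposition III.6.1]{H3} together with the correlation length condition of \cite{H2}, which holds here by \cite[Section III.1.2]{H3}. Part (iii) follows from (i) and the inequality $\partial_\beta\chi\succeq\zeta/4-\chi/2$ of \cite[Lemma III.2.1]{H3}. In particular, we use the critical logarithmic correction of \cite{H3} and do not reprove it.

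\subsection{About the proof}

The response of the model to a change in $\beta$ is governed by $W$. An inequality of Durrett and Nguyen \cite{DN} gives $W_r\preceq V_r^{1/2}$, so that $V_r\preceq W_r\preceq V_r^{1/2}$. Our central estimate says that the upper bound is sharp.

\begin{prop}\label{prop:rho}
If $d\ge3\alpha$ then $W_r/\sqrt{V_r}$ converges to a limit $\rho\in(0,\infty)$. If $d>3\alpha$ or $d=3\alpha\ge6$ then $V_r$ also converges to a positive limit.
\end{prop}

\noindent\textbf{On the computation of $W$.}
For $d=3\alpha\ge6$, a Fourier bootstrap in Section \ref{sec:mf} shows that the errors in the RG equations are logarithmically integrable. For $d=3\alpha<6$ they are not, and we show in Section \ref{sec:log} that the second-order terms cancel in the equation for $W/\sqrt V$. The situation resembles that of escape probabilities for four-dimensional random walk \cite{La}. The second-order expansion of \cite{H3} has relative error $o(1)$. This suffices for $V$, whose equation is self-correcting, but for $W$ we need to gain a power of $V$. We follow the scheme of \cite[Section III.6]{H3} with a new bound on the interaction of three clusters. We then differentiate the expansion in $\beta$ by interpolation.

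\medskip\noindent\textbf{On crossing the critical point.}
In Section \ref{sec:eos} we show that the magnetization nearly solves the inviscid Burgers equation in the variables $(r,h)$. The error is controlled for every $\beta$, supercritical or not, in the spirit of the differential inequalities of \cite{AB}. Following a characteristic from a scale just below the correlation length out to $r=\infty$ gives all three theorems.

\section{Cluster moments in the near-critical window}

From now on $d\ge3\alpha$, $\beta\in[\beta_c/2,2\beta_c]$, and $r\ge r_0$ for a large constant $r_0$. We write $\P,\E$ for $\P_{\beta,r},\E_{\beta,r}$. Until Section \ref{sec:eos} we only consider parameters with $\chi<\infty$. This is an open condition under which all moments of $|K|$ are finite \cite{AN}. We use the Harris, BK and Reimer \cite{Re} inequalities freely. All witnesses below are finite, since $J_r$ has finite range.

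\subsection{The flow equations}

Set
\[
a(r)=|J'(r)||B_r|\sim r^{-\alpha-1},\qquad t(r)=\int_r^\infty a(s)\,ds\sim\frac{r^{-\alpha}}\alpha,\qquad b=\frac{\one_{B_r}}{|B_r|},\qquad \dot f=\frac{\partial_rf}{\beta a(r)} .
\]
Derivatives in $r$ are those of absolutely continuous functions. \emph{Products and powers of elements of $\ell^1(\Z^d)$ are convolutions}, and $\langle b,f\rangle=\sum_yb(y)f(y)$.

Let $K_y^A$ be the cluster of $y$ off the vertex set $A$, which is empty if $y\in A$, and let
\[
\phi^A(y,z)=\P(y\lr z\text{, but not off }A).
\]
Given $K_x=A$ with $y\notin A$, the cluster $K_y$ has the law of $K_y^A$. Together with the Harris inequality this gives
\begin{equation}\label{eq:cov}
0\le\E F(K_x)\,\E G(K_y)-\E[F(K_x)G(K_y)\one(x\nlr y)]\le\E[F(K_x)G(K_y)\one(x\lr y)]
\end{equation}
for increasing $F,G\ge0$.

For a tuple $X$ of vertices, let $\tau[X]$ be the probability that $X$ lies in a single cluster. Let $\tau[X|Y]$ and $\tau[X|Y|Z]$ be the probabilities that each listed tuple lies in a single cluster and that these clusters are distinct. By \eqref{eq:cov},
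\[
0\le D[X;Y]:=\tau[X]\tau[Y]-\tau[X|Y]\le\tau[XY],
\]
where juxtaposition of tuples means concatenation. Russo's formula reads
\begin{equation}\label{eq:russo}
\dot\tau[X]=\sum_{\{X_1,X_2\}}\sum_{u,v}b(u-v)\,\tau[X_1u|X_2v],
\end{equation}
where the first sum is over unordered partitions of $X$ into two non-empty tuples. Define the symmetric functions $\tau(y)=\P(0\lr y)$, $T_p(y)=\E[|K|^p\one(y\in K)]$ and
\[
D_p(y)=\chi\,\E|K|^p-\E\bigl[|K|^p|K_y|\one(0\nlr y)\bigr]=\E\Bigl[|K|^p\sum_z\phi^K(y,z)\Bigr].
\]
By \eqref{eq:cov}, $\|D_p\|_1\le\E|K|^{p+2}$. Put $\cE_1=\langle b,D_1\rangle/\chi^2$ and $\cE_2=\langle b,D_2\rangle/(\chi S)$. Summing \eqref{eq:russo} and using translation invariance gives $\dot\chi=\chi^2(1-\cE_1)$ and $\dot S=3\chi S(1-\cE_2)$. Since $W=-\partial_\beta(1/\chi)$, we get
\begin{equation}\label{eq:flows}
\dot V=3\chi V(\cE_1-\cE_2),\qquad \dot W=\frac{1-\cE_1}\beta-\partial_\beta\cE_1,\qquad \dot\tau=b\tau^2-\Pi,
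\end{equation}
where $\Pi(y)=\sum_{u,v}b(u-v)D[0u;vy]\ge0$ has $\|\Pi\|_1=\cE_1\chi^2$. Theorem \ref{thm:input}(i) says that $\cE_1\to0$ at $\beta_c$.

We will often use the following form of Gr\"onwall's inequality.
\begin{quote}
(G) Let $g$ be positive, continuous, and regularly varying of index greater than $c\ge0$. If $f\ge0$, $f(r_0)\preceq1$, and $r\partial_rf\le cf+O(g)$ on $[r_0,R]$, then $f\preceq g$ on $[r_0,R]$, uniformly in $R$.
\end{quote}

\subsection{Derivatives in $\beta$}

The first lemma extends the fluctuation argument of \cite{DN} and \cite[Lemma III.2.2]{H3} to higher derivatives.

\begin{lemma}\label{lem:deriv}
Let $F$ and $G$ be functions of one and two vertex sets, with values in $\R$ or $\ell^1(\Z^d)$. Suppose that the norm of $F(A)$ is at most $|A|^p$ and that of $G(A,A')$ is at most $|A||A'|$. For $k,p\ge1$, the norms of
\[
\partial_\beta^k\,\E F(K)\qquad\text{and}\qquad\partial_\beta^k\,\E[G(K,K_y)\one(0\nlr y)]
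\]
are $O(\E|K|^{p+k/2})$ and $O(\chi\,\E|K|^{1+k/2})$ respectively.
\end{lemma}

\begin{proof}
Give each edge $e$ an interval of length $J_r(e)$ carrying a rate-$\beta$ Poisson process, and call $e$ open if its interval contains a point. Explore $K$ by scanning, one after another, the intervals of the edges touching it. Let $H\le|J||K|$ be the length scanned, $N$ the number of points found, and $Z=N-\beta H$.

Each outcome has probability proportional to $\beta^Ne^{-\beta H}$. The first derivative of the logarithm of this probability is $Z/\beta$, and each higher derivative is $O(N)$. So its $k$th derivative is the probability itself times $O((|Z|+\sqrt N)^k)=O(Y^k)$, where $Y=|Z|+\sqrt{|K|}$. Now $Z$ is a compensated Poisson process evaluated at the stopping time $H$. The Burkholder--Rosenthal inequality \cite{Bu} therefore gives $\E Y^q\preceq\E|K|^{q/2}$ for $q\ge2$. The first derivative in the statement is thus $O(\E Y^{2p+k})$, as claimed. These bounds are locally uniform in $\beta$, which justifies differentiating termwise.

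For the second, explore $K$ and then $K_y$ in the remaining graph, obtaining variables $Y_1$ and $Y_2$. The derivative is $O(\E[|K||K_y|\one(0\nlr y)(Y_1+Y_2)^k])$. Given the first exploration, the second cluster is stochastically smaller than $K$. Its conditional mean size is at most $\chi$, and the conditional mean of $Y_2^{2+k}$ is $O(\E|K|^{1+k/2})$. The claim follows.
\end{proof}

\begin{lemma}[The window]\label{lem:window}
There is $\delta>0$ such that if $r_0\le s\le r$ and $|\eps|\le\delta\zeta_r^{-1/2}$ then
\[
\E_{\beta,s}|K|^p\preceq\chi_s\zeta_s^{p-1}\quad(p\ge1),\qquad \beta a(s)\chi(\beta,s)\le\frac{1.13\alpha}s,
\]
and the ratios $\chi(\beta,s)/\chi_s$ and $S(\beta,s)/S_s$ lie in $[0.9,1.1]$ and equal $1+O(|\eps|\zeta_s^{1/2})$.
\end{lemma}

\begin{proof}
Choose $r_0$ so that $\beta_ca(s)\chi_s\le1.01\alpha/s$ for $s\ge r_0$, and take $\delta\le\beta_c/100$. Call $\beta\le1.01\beta_c$ \emph{good} if both ratios are at most $1.1$ for all $s\in[r_0,r]$. Every $\beta\le\beta_c$ is good, and good $\beta$ satisfy $\beta a\chi\le1.13\alpha/s$. Writing $S_{(p)}=\E_{\beta,s}|K|^p$, we have from \eqref{eq:russo} and \eqref{eq:cov} that
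\[
\dot S_{(p)}\le(p+1)\chi S_{(p)}+\sum_{j=1}^{p-2}\binom pjS_{(j+1)}S_{(p-j)} .
\]
Since $1.13(p+1)<2p-1$ for $p\ge3$, induction on $p$ and (G) give $S_{(p)}\preceq\chi_s\zeta_s^{p-1}$ for good $\beta$. The values at $r_0$ are bounded by the tree-graph inequality, and H\"older's inequality covers non-integer $p$.

Lemma \ref{lem:deriv} now shows that, at good $\beta$, both ratios have $\beta$-derivative $O(\zeta_s^{1/2})$, which is $O(\zeta_r^{1/2})$. If $\delta$ is small, the ratios therefore lie in $[0.95,1.05]$ at every good $\beta$ with $|\eps|\le\delta\zeta_r^{-1/2}$. By continuity in $\beta$, the whole window is good.
\end{proof}

Apply Lemma \ref{lem:deriv} to $\tau$ and $\dot\tau$. The latter is a $b$-average of two-cluster expectations, by \eqref{eq:russo} and translation invariance. For $|\eps|\le\delta\zeta_r^{-1/2}$ we obtain
\begin{equation}\label{eq:apriori}
\|\partial_\beta^k\tau\|_1\preceq\chi_r\zeta_r^{k/2},\qquad
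\|\partial_\beta^k\Pi\|_1\preceq\chi_r^2\zeta_r^{k/2},\qquad
|\partial_\beta^k\cE_1|\preceq\zeta_r^{k/2}.
\end{equation}
In particular $W_r\preceq V_r^{1/2}$. Let $I_r=[\beta_c-\delta\zeta_r^{-1/2},\beta_c]$. The next lemma is the Landau--Kolmogorov inequality.

\begin{lemma}\label{lem:interp}
Let $f$ be a smooth function from $I_r$ to a Banach space, let $k\ge2$, and let $0<\eta\preceq1$. If $f=O(\eta)$ and $f^{(k)}=O(\zeta_r^{k/2})$ on $I_r$, then $f'(\beta_c)=O(\eta^{1-1/k}\zeta_r^{1/2})$.
\end{lemma}

\begin{proof}
Use a one-sided difference formula for $f'(\beta_c)$ with $k$ equally spaced nodes in $I_r$, exact on polynomials of degree less than $k$. With spacing $u$, Taylor's theorem gives $f'(\beta_c)=O(\eta/u+u^{k-1}\zeta_r^{k/2})$. Take $u\asymp\eta^{1/k}\zeta_r^{-1/2}$.
\end{proof}

\section{The absence of logarithmic corrections for $d=3\alpha\ge6$}\label{sec:mf}

In this section we prove Proposition \ref{prop:rho} when $d>3\alpha$ or $d=3\alpha\ge6$. Evaluating at $(\beta_c,r)$, define
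\[
\Theta_r=\chi_r\|b\tau^2\|_\infty,\qquad \omega_r=\frac1{\chi_r}\sup_x\E_{\beta_c,r}|K\cap(x+B_r)| .
\]

\begin{prop}\label{prop:Theta}
If $d>3\alpha$ or $d=3\alpha\ge6$ then $\Theta_r\preceq(\log r)^{-2}$. In the second case we also have $\omega_r\to0$.
\end{prop}

We first explain why this is enough.

\begin{lemma}\label{lem:diagram}
If $\beta\le\beta_c$ then $\Pi\le\chi^{-1}\Theta_r\tau^3$ pointwise, $\cE_1\le\Theta_r$, and $\cE_2\le3\Theta_r$.
\end{lemma}

\begin{proof}
By BK, $\phi^A(v,y)\le\sum_{w\in A}\tau(w-v)\tau(y-w)$. Using the tree-graph inequality,
\[
D[0u;vy]=\E[\one(u\in K)\phi^K(v,y)]\le\sum_{w,z}\tau(z)\tau(u-z)\tau(w-z)\tau(w-v)\tau(y-w).
\]
Summing against $b(u-v)$ produces a factor $(b\tau^2)(w-z)\le\Theta_r/\chi$. This proves the first two claims.

Similarly, $\langle b,D_2\rangle\le\chi\,(b\tau T_2)(0)$. Suppose that $0,x_1,x_2,w$ are connected. Then there is a vertex $z$ with edge-disjoint connections to $w$, to one of $0,x_1,x_2$, and jointly to the other two. By BK, $T_2\le S\tau^2+2\chi\tau T_1$ pointwise. Since $\|T_1\|_1=S$, we get $(b\tau T_2)(0)\le3\chi S\|b\tau^2\|_\infty\le3S\Theta_r$.
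\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rho} for $d>3\alpha$ or $d=3\alpha\ge6$, given Proposition \ref{prop:Theta}]
By \eqref{eq:flows} and Lemma \ref{lem:diagram}, $\partial_r\log V_r=O(r^{-1}(\log r)^{-2})$. So $V_r$ has a positive limit. Lemma \ref{lem:interp} with $k=4$ gives $\partial_\beta\cE_1=O((\log r)^{-3/2}\chi_r)$ at $\beta_c$. Hence $\partial_rW_r=O(r^{-1}(\log r)^{-3/2})$, and $W_r$ converges. The limit is positive by Theorem \ref{thm:input}(iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Theta}]
We always have $\Theta_r\le\chi_r^3/|B_r|\preceq r^{3\alpha-d}$. So assume $d=3\alpha\ge6$, whence $\alpha\ge2$, and work at $\beta_c$.

Write $|k|$ for the dual norm. Recall that $\hat\tau\ge0$ \cite{AN}, and put $u_r(k)=\hat\tau(k)/\chi\in[0,1]$ and $v=1-u$. Esseen's concentration inequality \cite{Es} states that $\sup_x\sum_{y\in x+B_r}f(y)\preceq r^d\int_{|k|\le1/r}|\hat f|\,dk$ for summable $f\ge0$. It gives
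\begin{equation}\label{eq:esseen}
\Theta_r\preceq\int_{|p|\le1}u_r(p/r)^2\,dp,\qquad\omega_r\preceq\int_{|p|\le1}u_r(p/r)\,dp .
\end{equation}
At scale $s$ we have $1-\hat b(k)\succeq|k|^2s^2$ for $|k|\le1/s$. From \eqref{eq:flows},
\[
-\frac{\dot u}\chi=uv+(1-\hat b)u^2+v\cE_1-\Delta,\qquad\text{where}\quad\Delta=\frac1{\chi^2}\sum_y\Pi(y)(1-\cos k\cdot y).
\]
Clearly $\Delta\le2\cE_1$. Lemma \ref{lem:diagram} also gives $\Delta\le\Theta(1-u^3)\le3\Theta v$. Therefore
\begin{equation}\label{eq:uflow}
-\dot u/\chi\ge uv+(1-\hat b)u^2-\min\{2\cE_1,3\Theta v\}.
\end{equation}

\emph{Step 1: $u_r(p/r)\to0$ for each $0<|p|\le1$.} Suppose that $u_r(k)\ge\eta$, with $k=p/r$ and $\eta\in(0,1/2]$ fixed, along a sequence $r\to\infty$. Fix $\lambda>1$. Since $\cE_1\to0$, \eqref{eq:uflow} shows that for large $r$ the map $s\mapsto u_s(k)$ on $[r/\lambda,r]$ is decreasing whenever its value is in $[\eta/2,\eta]$. Hence $u_s(k)\ge\eta/2$ on this whole interval. The non-negative function $z=1/\hat\tau(k)-1/\chi$ then satisfies
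\[
\dot z=1-\hat b-\cE_1+\hat\Pi/\hat\tau^2\ge1-\hat b-o(1).
\]
Integrating and using $\alpha\ge2$,
\[
\frac1\eta\ge\chi_rz(r)\ge c\,r^\alpha\int_{r/\lambda}^r\frac{|p|^2s^2}{r^2}\,s^{-\alpha-1}\,ds-o(1)\ge c|p|^2\log\lambda-o(1).
\]
This is false for large $\lambda$. By \eqref{eq:esseen} and dominated convergence, $\Theta_r\to0$ and $\omega_r\to0$.

\emph{Step 2: the rate.} Let $r$ be large, $k=p/r$, and $\bar\Theta=\sup_{s\ge\sqrt r}\Theta_s\le1/6$. Put $w=u-3\bar\Theta$ and $\gamma=v+w=1-3\bar\Theta$. On $[\sqrt r,r]$, inequality \eqref{eq:uflow} gives $-\dot w/\chi\ge vw+(1-\hat b)u^2$.

Suppose that $w>0$ at scale $r$. Since $w$ is non-increasing while positive, it is positive on the whole interval. The ratio $Y=v/w\ge0$ satisfies
\[
\dot Y=-\gamma\dot w/w^2\ge\gamma\chi(Y+1-\hat b).
\]
Since $\dot\chi\le\chi^2$, the integrating factor between scales $s$ and $r$ is at least $(\chi_r/\chi_s)^\gamma\succeq(r/s)^{2\gamma}$. Thus
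\[
Y(r)\succeq|p|^2\int_{\sqrt r}^r\Bigl(\frac sr\Bigr)^{6\bar\Theta}\frac{ds}s\succeq|p|^2\min\{\log r,1/\bar\Theta\}.
\]
Whether or not $w>0$, it follows that $u_r(p/r)\preceq|p|^{-2}(\bar\Theta+1/\log r)$. As $d>4$, \eqref{eq:esseen} yields $\Theta_r\preceq\bar\Theta^2+(\log r)^{-2}$.

The numbers $\vartheta_j=\sup\{\Theta_r:\log r\ge2^j\}$ therefore satisfy $\vartheta_{j+1}\le C(\vartheta_j^2+4^{-j})$ for large $j$, and they tend to zero by Step 1. So eventually $\vartheta_{j+1}\le\vartheta_j/8+C4^{-j}$, which gives $\vartheta_j\preceq4^{-j}$.
\end{proof}

\section{Logarithmic corrections to the $\beta$ derivative}\label{sec:log}

In this section $d=3\alpha<6$, and we complete the proof of Proposition \ref{prop:rho}. We fix $R$ and $\beta\in I_R$ and consider scales $r_0\le r\le R$. All estimates are uniform in these parameters, and errors in $\ell^1$-valued identities are measured in $\ell^1$. By Lemma \ref{lem:window},
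\[
\chi\asymp\chi_r,\qquad V\asymp V_r\asymp(\log r)^{-1/2},\qquad|B_r|\asymp\chi^3,\qquad\E|K|^p\preceq\chi\zeta^{p-1}.
\]
The bound $\|D_p\|_1\le\E|K|^{p+2}$ then gives $\cE_1,\cE_2\preceq V^2$, so that
\begin{equation}\label{eq:first}
\dot\chi=\chi^2(1+O(V^2)),\qquad\dot V=O(V^3\chi),\qquad\dot\tau=b\tau^2+O(V^2\chi^2).
\end{equation}
The first two formulae below are quantitative versions of \cite[Theorem III.6.6]{H3}, valid also off criticality.

\begin{prop}[Second-order corrections]\label{prop:second}
We have
\[
D_1=V^2\chi^2\tau^3+O(V^3\chi^5),\qquad D_2=V^3(\chi^4\tau^3+2\chi^3\tau^4)+O(V^4\chi^7).
\]
At $\beta=\beta_c$ we also have $\partial_\beta\tau=W\tau^2+O(V^{3/2}\chi^2)$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:rho} for $d=3\alpha<6$, given Proposition \ref{prop:second}]
Since $\|b\|_\infty\asymp\chi^{-3}$,
\begin{equation}\label{eq:E12}
\cE_1=V^2\langle b,\tau^3\rangle+O(V^3),\qquad\cE_2-\cE_1=2V^2\chi^{-1}\langle b,\tau^4\rangle+O(V^3).
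\end{equation}
We wish to differentiate the first formula in $\beta$. Let $r$ be large, $\beta\in I_r$, and $s=rV_r^{1/\alpha}$, so that $|\eps|\zeta_s^{1/2}\preceq V_r$. Lemma \ref{lem:window} gives $V(\beta,s)=V_s(1+O(V_r))$. By \eqref{eq:first}, $\log V$ changes by $O(V_r^2\log(r/s))=O(V_r)$ between scales $s$ and $r$, both at $\beta$ and at $\beta_c$. Hence $V(\beta,r)=V_r(1+O(V_r))$.

The function $f(\beta)=\cE_1-V_r^2\langle b,\tau^3\rangle$ is therefore $O(V_r^3)$ on $I_r$. By \eqref{eq:apriori} it satisfies $f^{(k)}=O(\zeta_r^{k/2})$. Lemma \ref{lem:interp} with $k=12$ gives $f'(\beta_c)=O(V_r^{11/4}\zeta_r^{1/2})=O(V_r^{13/4}\chi_r)$. With the last formula of Proposition \ref{prop:second}, we find that at $\beta_c$
\[
\partial_\beta\cE_1=3V^2W\langle b,\tau^4\rangle+O(V^{13/4}\chi).
\]
Let $\rho_r=W_r/\sqrt{V_r}$. By \eqref{eq:flows}, \eqref{eq:E12} and $W\preceq V^{1/2}$,
\[
\dot\rho=V^{-1/2}\Bigl[O(1)-\partial_\beta\cE_1+\tfrac32W\chi(\cE_2-\cE_1)\Bigr]=O(V^{11/4}\chi),
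\]
because the terms containing $\langle b,\tau^4\rangle$ cancel. Thus $\partial_r\rho_r=O(r^{-1}(\log r)^{-11/8})$, and
\[
\rho_r=\rho+O\bigl((\log r)^{-3/8}\bigr)
\]
for some finite $\rho$. Theorem \ref{thm:input}(iii) gives $\rho_r\succeq V_r^{1/2}\asymp(\log r)^{-1/4}$. Since $3/8>1/4$, we must have $\rho>0$.
\end{proof}

\subsection{Correction asymptotics}

We now prove Proposition \ref{prop:second}, postponing one estimate to Section \ref{sec:triple}. The estimate concerns the symmetric function of three tuples
\[
U[X;Y;Z]=\tau[X|Y|Z]-\tau[X]\tau[Y]\tau[Z]+\tau[X]D[Y;Z]+\tau[Y]D[X;Z]+\tau[Z]D[X;Y].
\]

\begin{lemma}[Triple interactions]\label{lem:triple}
Let $X,Y,Z$ have lengths $i\ge2$, $j\ge2$ and $2$. Then
\[
\sum|U[X;Y;Z]|\preceq\chi^3\zeta^{i+j-1},
\]
where one of the $i+j+2$ points is fixed and the others are summed over $\Z^d$.
\end{lemma}

\begin{lemma}\label{lem:system}
The following equations hold:
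\begin{align}
\dot T_1&=(\chi+2b\tau)T_1+O(V^3\chi^4),\label{eq:T1}\\
\dot T_2&=(2\chi+2b\tau)T_2+ST_1+2bT_1^2+O(V^4\chi^6),\label{eq:T2}\\
\dot D_1&=(2\chi+2b\tau)D_1+bT_1^2+O(V^3\chi^6),\label{eq:D1}\\
\dot D_2&=(3\chi+2b\tau)D_2+(S+2bT_1)D_1+bT_1T_2+O(V^4\chi^8).\label{eq:D2}
\end{align}
The error in \eqref{eq:T1} is pointwise non-positive.
\end{lemma}

\begin{proof}
The function $T_p(y)$ is the sum of $\tau[0yx_1\cdots x_p]$ over the $x_i$. In \eqref{eq:russo}, replace $\tau[X_1u|X_2v]$ by $\tau[X_1u]\tau[X_2v]$. If $X$ has length $n$, the resulting error is non-positive and has total mass $O(|B_r|^{-1}\E|K|^{n+1})=O(V\zeta^{n-1})$.

For $T_1$, splitting off $x_1$ gives $\chi T_1$, and splitting off $0$ or $y$ gives $b\tau T_1$ each. For $T_2$, the four splittings with a singleton give $(2\chi+2b\tau)T_2$. The splitting $0y|x_1x_2$ gives $ST_1$, and the other two give $bT_1^2$ each. This proves \eqref{eq:T1} and \eqref{eq:T2}. These two equations do not use Lemma \ref{lem:triple}.

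A new edge can create the event counted by $\tau[X|Y]$, by joining two parts of $X$ or of $Y$. It can also destroy the event, by joining $X$ to $Y$. Russo's formula and the definition of $U$ thus give the exact identity
\begin{multline*}
\dot D[X;Y]=\Sigma[X;Y]+\Sigma[Y;X]+\sum_{u,v}b(u-v)\bigl(\tau[Xu]\tau[Yv]-D[Xu;Yv]\bigr),\quad\text{where}\\
\Sigma[X;Y]=\sum_{\{X_1,X_2\}}\sum_{u,v}b(u-v)\bigl(\tau[X_1u]D[X_2v;Y]+\tau[X_2v]D[X_1u;Y]-U[X_1u;X_2v;Y]\bigr).
\end{multline*}
We obtain $D_p(y)$ by taking $X=0x_1\cdots x_p$ and $Y=yy_1$ and summing over the $x_i$ and $y_1$. Let $n=p+3\in\{4,5\}$. In each $U$ term the three lengths are at least $2$ and add up to $n+2\le7$, so one of them equals $2$. By Lemma \ref{lem:triple} these terms have total mass $O(|B_r|^{-1}\chi^3\zeta^{n-1})=O(\zeta^{n-1})$. The term $D[Xu;Yv]$ has mass $O(V\zeta^{n-1})$, as before.

It remains to list the main terms. The sum $\Sigma[Y;X]$ gives $(\chi+b\tau)D_p$, and the term $\tau[Xu]\tau[Yv]$ gives $bT_1T_p$. The sum $\Sigma[X;Y]$ gives $(\chi+b\tau)D_1$ when $p=1$. When $p=2$ it gives $(2\chi+b\tau)D_2+(S+2bT_1)D_1$.
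\end{proof}

Equation \eqref{eq:T1} does not forget its initial condition through growth alone. The next lemma uses the smoothing effect of $b$ instead.

\begin{lemma}\label{lem:smooth}
Let $\gamma\in\{2,3\}$. Suppose that $\Xi=\Xi(r)\in\ell^1(\Z^d)$ satisfies
\[
\sum_y\Xi(y)=0,\qquad\sum_y(r+\|y\|)|\Xi(y)|\preceq r\chi^2,\qquad\dot\Xi=2b\tau\,\Xi+O(V^\gamma\chi^3).
\]
Then $\|\Xi\|_1\preceq V^{\gamma-1/2}\chi^2$.
\end{lemma}

\begin{proof}
We may assume that $r$ is large. Let $s=V_r^5r$, and note that $V\asymp V_r$ on $[s,r]$. For $s\le u\le w\le r$, let $Q_{u,w}=\exp(2\int_u^w\beta a\,b\tau)$, the exponential being taken in the convolution algebra. By \eqref{eq:first} and $V_r^2\log(r/s)\preceq1$, we have $\|Q_{u,w}\|_1\preceq(\chi_w/\chi_u)^2$. Duhamel's formula gives
\[
\Xi(r)=Q_{s,r}\,\Xi(s)+O\bigl(V_r^\gamma\chi_r^2\log(r/s)\bigr).
\]
At scale $u$, the kernel $b$ differs from its translate by $y$ by $O(\|y\|/u)$ in $\ell^1$. Since $\Xi(s)$ has sum zero, its convolution with this kernel has norm $O(\chi_s^2s/u)$. Differentiating $Q_{s,u}\Xi(s)$ in $u$ gives
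\[
\|Q_{s,r}\,\Xi(s)\|_1\preceq\chi_s^2+\int_s^r\chi_u^2\,\frac su\,\frac{du}u\preceq\chi_r^2\Bigl(\frac sr\Bigr)^{2/3}\le V_r^3\chi_r^2,
\]
where we used $2\alpha\ge2/3$. Finally, $\log(r/s)\preceq V_r^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:second}]
Take first $\Xi=T_1/\chi-V\tau^2$, which has sum zero. Its spatial moment is controlled by the tree-graph bound $T_1\le\chi\tau^2$, Theorem \ref{thm:input}(ii), and monotonicity in $\beta$. By \eqref{eq:first} and \eqref{eq:T1}, Lemma \ref{lem:smooth} applies with $\gamma=3$. Hence $T_1=\tilde T_1+O(V^2\chi^3)$, where $\tilde T_1=V\chi\tau^2$. Put
\[
\tilde T_2=V^2(\chi^3\tau^2+2\chi^2\tau^3),\qquad\tilde D_1=V^2\chi^2\tau^3,\qquad\tilde D_2=V^3(\chi^4\tau^3+2\chi^3\tau^4).
\]
By \eqref{eq:first}, their dot-derivatives are, up to the errors in \eqref{eq:T2}--\eqref{eq:D2},
\begin{gather*}
V^2(3\chi^4\tau^2+4\chi^3\tau^3+2\chi^3b\tau^3+6\chi^2b\tau^4),\qquad V^2(2\chi^3\tau^3+3\chi^2b\tau^4),\\
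V^3(4\chi^5\tau^3+6\chi^4\tau^4+3\chi^4b\tau^4+8\chi^3b\tau^5).
\end{gather*}
These are exactly the main terms of \eqref{eq:T2}--\eqref{eq:D2} evaluated at $\tilde T_1,\tilde T_2,\tilde D_1,\tilde D_2$.

Let $f$ be $\|T_2-\tilde T_2\|_1$ or $\|D_1-\tilde D_1\|_1$. Subtracting equations gives $\dot f\le4\chi f+O(V^3\chi^6)$. Since $4\cdot1.13<5$, (G) yields $f\preceq V^3\chi^5$. Then $f=\|D_2-\tilde D_2\|_1$ satisfies $\dot f\le5\chi f+O(V^4\chi^8)$. Since $5\cdot1.13<7$, (G) yields $f\preceq V^4\chi^7$.

For the last claim, take $\beta=\beta_c$ and $\Xi=\partial_\beta\tau-W\tau^2$, which has sum zero. Its spatial moment is controlled by the BK bound $0\le\partial_\beta\tau\le\tau J_r\tau$ and Theorem \ref{thm:input}(ii). Differentiating \eqref{eq:flows} in $\beta$ shows that the dot-derivative of $\partial_\beta\tau$ is
\[
2b\tau\,\partial_\beta\tau-\partial_\beta\Pi+\dot\tau/\beta .
\]
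We have $\Pi=O(V^2\chi^2)$ and $\cE_1=O(V^2)$ on $I_r$. So \eqref{eq:apriori} and Lemma \ref{lem:interp} with $k=4$ give $\partial_\beta\Pi=O(V^2\chi^3)$ and $\dot W=O(V^2\chi)$. Thus $\dot\Xi=2b\tau\Xi+O(V^2\chi^3)$, and Lemma \ref{lem:smooth} applies with $\gamma=2$.
\end{proof}

\subsection{Triple interactions}\label{sec:triple}

The events called redundancy and tag team below come from \cite[Section III.6.3]{H3}, as does the use of three-point functions for the second of them. The power gain comes from replacing the chemical distance estimates used there by a bound on the capacity
\[
\Capa(A)=\sum_{z,z'}\phi^A(z,z').
\]
The definition of $D_p$ gives
\begin{equation}\label{eq:cap}
\E\bigl[|K|^p\Capa(K)\bigr]=\|D_p\|_1\preceq\chi\zeta^{p+1}.
\end{equation}
This is smaller by a factor $V$ than what the BK bound $\Capa(A)\le\chi^2|A|$ would give.

We also need an $\ell^2$ bound. The sign of the error in \eqref{eq:T1} gives $\dot f\le\chi f+2\chi S\|b\|_2$ for $f=\|T_1\|_2$. The function $S_r|B_r|^{-1/2}$ is regularly varying of index $3\alpha/2>1.13\alpha$. Hence (G) gives
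\begin{equation}\label{eq:l2}
\|T_1\|_2^2\preceq S^2/|B_r|\asymp V\chi\zeta .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:triple}]
By translation invariance it does not matter which point is fixed. Let $x,y$ be the first points of $X,Y$, and write $Z=zz'$. Let $A=K_x$ in one configuration. Let $A'=K_y$ and $A''=K_y^A\subseteq A'$ in an independent configuration. Put $F(A)=\one(X\subseteq A)$, $G(A)=\one(Y\subseteq A)$ and $\phi(A)=\phi^A(z,z')$. Exploring the clusters in order gives
\begin{align*}
\tau[X|Y|Z]&=\E\bigl[F(A)G(A'')(\tau[Z]-\phi(A\cup A''))\bigr],&D[X;Z]&=\E[F(A)\phi(A)],\\
D[X;Y]&=\E\bigl[F(A)(G(A')-G(A''))\bigr],&D[Y;Z]&=\E[G(A')\phi(A')].
\end{align*}
Hence $U=U_1+U_2+U_3$, where
\begin{align*}
U_1&=\E\bigl[F(A)\bigl(G(A')\phi(A')-G(A'')\phi(A'')\bigr)\bigr],\\
U_2&=\E\bigl[F(A)\phi(A)\bigl(G(A')-G(A'')\bigr)\bigr],\\
U_3&=\E\bigl[F(A)G(A'')\bigl(\phi(A)+\phi(A'')-\phi(A\cup A'')\bigr)\bigr].
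\end{align*}

\emph{The term $U_1$.} The functions $F$ and $G\phi$ are increasing. So \eqref{eq:cov} gives $0\le U_1\le\E[(FG\phi)(K_x)]$. By \eqref{eq:cap}, the sum is at most $\E[|K|^{i+j-1}\Capa(K)]\preceq\chi\zeta^{i+j}\le\chi^3\zeta^{i+j-1}$.

\emph{The term $U_2$.} Suppose that $Y$ is connected, but not off $A$. Then a minimal open tree spanning $Y$ contains some $w\in A$. So $Y$ splits into non-empty $Y_1,Y_2$ such that $Y_1w$ and $Y_2w$ are connected disjointly. By BK, the sum over $Y$ of the probability of this event is $O(|A|\chi^2\zeta^{j-2})$. Thus
\[
\sum U_2\preceq\chi^2\zeta^{j-2}\,\E[|K|^i\Capa(K)]\preceq\chi^3\zeta^{i+j-1}.
\]

\emph{The term $U_3$.} Fix the disjoint sets $A,A''$, and consider a third configuration in which $z\lr z'$. Say that a set \emph{cuts} if $z$ is not connected to $z'$ off it. The bracket in $U_3$ is the difference of the probabilities of the following two events.

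\emph{Redundancy: both $A$ and $A''$ cut.} Let $w$ be the last vertex in $A\cup A''$ on an open simple path from $z$ to $z'$. If $w\in A''$, the rest of the path avoids $A$, so $z$ is not connected to $w$ off $A$. The initial part of the path, together with the closed edges touching $K_z$, witnesses that $z\lr w$ but not off $A$. The final part witnesses $w\lr z'$ disjointly. The case $w\in A$ is symmetric. By Reimer's inequality, the probability of redundancy is at most
\begin{equation}\label{eq:red}
\sum_{w\in A''}\phi^A(z,w)\tau[wz']+\sum_{w\in A}\phi^{A''}(z,w)\tau[wz'].
\end{equation}

\emph{Tag team: neither set cuts, but their union does.} Let $C$ be the cluster of $z$ off $A\cup A''$. Take an open path to $z'$ avoiding $A''$, and let $w\in A$ be the vertex following its last visit to $C$. Define $w'\in A''$ in the same way from a path avoiding $A$. The open edges touching $C$ connect $z,w,w'$. The final parts of the two paths avoid $C$ and connect $w,w',z'$. By BK, the probability is at most
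\begin{equation}\label{eq:tag}
\sum_{w\in A}\sum_{w'\in A''}\tau[zww']\,\tau[ww'z'].
\end{equation}

The bounds \eqref{eq:red} and \eqref{eq:tag}, and the weight $G(A'')$, are increasing in $A''$. We may therefore replace $A''$ by $A'$, which is independent of $A$. For each $w$ we have $\sum_Y\E[G(A')\one(w\in A')]=\E|K|^j$. The first sum in \eqref{eq:red} thus contributes
\[
\chi\,\E|K|^j\,\E[|K|^{i-1}\Capa(K)]\preceq\chi^3\zeta^{i+j-1}.
\]
The second is the same with $i$ and $j$ exchanged. Summing \eqref{eq:tag} over $z,z'$ gives $\sum_{w,w'}T_1(w-w')^2$. By \eqref{eq:l2}, it contributes $\E|K|^i\,\E|K|^j\,\|T_1\|_2^2\preceq V\chi^3\zeta^{i+j-1}$.
\end{proof}

\section{The equation of state}\label{sec:eos}

We return to general $d\ge3\alpha$, and now allow the cut-off model to be supercritical. For $h>0$ define
\[
M=M_{\beta,r}(h)=\E[1-e^{-h|K|}],\qquad q=q_{\beta,r}(h)=\partial_hM=\E[|K|e^{-h|K|}],
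\]
where infinite clusters contribute zero to any expectation containing $e^{-h|K|}$. Let $M^A(y)$ and $q^A(y)$ be the same expectations with $K_y^A$ in place of $K$. If $\cG$ is an independent \textbf{ghost} set containing each vertex with probability $1-e^{-h}$, then $M=\P(0\lr\cG)$. Russo's formula and translation invariance give
\begin{equation}\label{eq:Mflow}
\dot M=\E\bigl[|K|e^{-h|K|}\langle b,M^K\rangle\bigr],\qquad
\dot q=\E\bigl[|K|e^{-h|K|}\bigl(\langle b,q^K\rangle-|K|\langle b,M^K\rangle\bigr)\bigr].
\end{equation}
In particular $\dot M\le Mq$. The elementary inequality $x^je^{-hx/2}\preceq h^{-j}(1-e^{-hx})$ gives
\begin{equation}\label{eq:elem}
\E\bigl[|K_z^A|^je^{-h|K_z^A|/2}\bigr]\preceq M/h^j\qquad\text{for all }j\ge1,\ z\text{ and }A.
\end{equation}

\subsection{Comparison with the Burgers equation}

The errors will be measured by
\[
\kappa(r)=r^{2\alpha-d}\min\bigl\{1,(1+|\eps|r^\alpha)\omega_r\bigr\}.
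\]

\begin{lemma}\label{lem:screen}
Suppose that $0<h\le1$ and $M\preceq h\chi_r$. For every finite set $A$,
\[
M-\langle b,M^A\rangle\le Ch\kappa(r)|A|\qquad\text{and}\qquad\langle b,q^A\rangle-q\le C\kappa(r)|A| .
\]
\end{lemma}

\begin{proof}
Let $\Gamma=\sup_{z,L}\E[|K_z^L\cap B_r|e^{-h|K_z^L|/2}]$, where $L$ ranges over all vertex sets. Taking $z=0$ and $L=\Z^d\setminus\{0\}$ shows that $\Gamma\ge1/2$. We claim that
\begin{equation}\label{eq:Gamma}
\Gamma\preceq\chi_r\min\{1,(1+|\eps|\chi_r)\omega_r\}.
\end{equation}
The bound $\Gamma\preceq\chi_r$ is \eqref{eq:elem}, and $\Gamma\le\omega_r\chi_r$ if $\eps\le0$. If $\eps>0$, write the configuration as the union of independent configurations with parameters $\beta_c$ and $\eps$, and use a ghost of intensity $h/2$. Suppose that $y\in K_z^L$ and that $K_z^L$ contains no ghost. A simple open path from $z$ to $y$ off $L$ is either $\beta_c$-open or has a last edge $uv$ that is not. In the latter case three events occur disjointly: $K_z^L$ contains $u$ and no ghost; $uv$ is $\eps$-open; and $v$ is joined to $y$ by a $\beta_c$-open path. Reimer's inequality and \eqref{eq:elem} give $\Gamma\le\omega_r\chi_r(1+C\eps M/h)$. This proves \eqref{eq:Gamma}.

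Now delete the vertices of $A$ one at a time, and consider the step from $L$ to $L'=L\cup\{w\}$. Let $E_y$ be the event that $y\lr\cG$ off $L$ but not off $L'$. Then
\[
M^L(y)-M^{L'}(y)=\P(E_y),\qquad q^{L'}(y)-q^L(y)\le\E\bigl[|K_y^{L'}|\one(E_y)\bigr].
\]
For $y=w$ these are at most $M\le2M\Gamma$ and $0$. For $y\ne w$, the event $E_y$ requires that $K_y^{L'}$ contains no ghost, that an open edge joins it to $w$, and that $w\lr\cG$ off $K_y^{L'}$. Given $K_y^{L'}$, these three events are independent. The second has probability at most $\beta\sum_{z\in K_y^{L'}}J(z,w)$, and the third has probability at most $M$. So for $j\in\{0,1\}$,
\[
\sum_{y\in B_r\setminus\{w\}}\E\bigl[|K_y^{L'}|^j\one(E_y)\bigr]\le\beta M\sum_zJ(z,w)\,\E\bigl[|K_z^{L'}\cap B_r||K_z^{L'}|^je^{-h|K_z^{L'}|}\bigr]\preceq\frac{M\Gamma}{h^j}.
\]
Sum over the $|A|$ steps, and note that $M\Gamma/|B_r|\preceq h\kappa(r)$.
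\end{proof}

\begin{prop}\label{prop:compare}
There is a constant $C_1$ with the following property. Let $s\ge r_0$, $m>0$ and $h\ge0$. For $r\ge s$ put $h_r=h+\beta t(r)m$ and $f(r)=M_{\beta,r}(h_r)$, and assume that $h_s\le1$.
\begin{enumerate}
\item[(i)] If $f(s)<m$, then $f(r)<m$ for all $r\ge s$, and $M_\beta(h)\le m$.
\item[(ii)] If $f(s)\ge m+2\mu$, where $C_1\int_s^\infty\kappa(r)\frac{dr}r\le\mu\le m$, then $f(r)\ge m+\mu$ for all $r\ge s$, and $M_\beta(h)\ge m$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\dot h_r=-m$, we have $\dot f=\dot M-mq$.

(i) We have $\dot f\le(f-m)q$, so $f-m$ stays negative. If $h>0$ then $M_\beta(h)=\lim_rM_{\beta,r}(h)\le m$. If $h=0$, the hypothesis persists for small $h>0$, and we use monotonicity in $h$.

(ii) Whenever $m\le f\le3m$ we have $M/h_r\le3/(\beta t(r))\preceq\chi_r$. Lemma \ref{lem:screen}, \eqref{eq:Mflow} and \eqref{eq:elem} then give
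\[
\dot f\ge(f-m)q-Ch_r\kappa(r)\,\E[|K|^2e^{-h_r|K|}]\ge-C'\kappa(r)\chi_r .
\]
That is, $\partial_rf\ge-C''\kappa(r)/r$. If $C_1>C''$, then $f$ cannot fall from $m+2\mu$ to $m+\mu$. Finally, $M_\beta(h_r)\ge f(r)\ge m$, and $h_r\downarrow h$.
\end{proof}

\subsection{The initial condition}

Let $\sigma=\sqrt{\eps^2+h}$. We work along a sequence with $\sigma\to0$ and $(\eps/\sigma,h/\sigma^2)\to(\hat\eps,\hat h)$. By compactness, it suffices to prove the theorems along such sequences. Fix $x>0$ and then a small $\eta\in(0,\delta)$. Choose the scale $s$ so that $\zeta_s^{1/2}=\eta/\sigma$, and put
\[
\nu=\frac{\chi_s}{\zeta_s},\qquad m=x\eta\nu=\frac{x\sigma}{\sqrt{V_s}} .
\]
Below, $o(1)$ refers to the limit $\sigma\to0$ with $x$ and $\eta$ fixed. The constants in $O(\eta^j)$ may depend on $x$.

We have $s\to\infty$ and $\log s\sim\alpha^{-1}\log(1/\sigma)$. By Theorem \ref{thm:input}(ii) and Proposition \ref{prop:rho}, we can define constants $\sA,\sB>0$, independent of $\eta$, by
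\begin{equation}\label{eq:AB}
\sqrt{2/V_s}\sim\sA\,\ell(\sigma^{-2}),\qquad\sB=\rho/\sqrt2 .
\end{equation}
Since $\beta t(s)\chi_s\to1$, we have $\zeta_sh_s=x\eta+\hat h\eta^2+o(1)$. Taylor's theorem, \eqref{eq:apriori} and Proposition \ref{prop:rho} give
\begin{equation}\label{eq:chiinit}
\chi(\beta,s)=\chi_s\bigl(1+\rho\hat\eps\eta+O(\eta^2)+o(1)\bigr).
\end{equation}
Lemma \ref{lem:window} gives $S(\beta,s)=\chi_s\zeta_s(1+O(\eta))$ and $\E_{\beta,s}|K|^3\preceq\chi_s\zeta_s^2$. Expanding the exponentials,
\begin{align}
M_{\beta,s}(h_s)-m&=\nu\eta^2\bigl(P(x)+O(\eta)+o(1)\bigr),\qquad P(x):=\hat h+\rho\hat\eps x-\tfrac12x^2,\label{eq:Minit}\\
q_{\beta,s}(h_s)&=\chi_s\bigl(1+(\rho\hat\eps-x)\eta+O(\eta^2)+o(1)\bigr).\label{eq:qinit}
\end{align}
For $\lambda\ge1$ we have
\[
\frac{\kappa(\lambda s)}\nu\preceq\lambda^{-\alpha}\,s^{3\alpha-d}\,V_s\,\min\bigl\{1,(1+|\eps|\lambda^\alpha s^\alpha)\omega_{\lambda s}\bigr\}.
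\]
If $d>3\alpha$ then $s^{3\alpha-d}\to0$. If $d=3\alpha<6$ then $V_s\to0$. If $d=3\alpha\ge6$ then $|\eps|s^\alpha\preceq1$ and $\omega_{\lambda s}\to0$. In every case,
\begin{equation}\label{eq:kappa}
\kappa(\lambda s)/\nu\preceq\lambda^{-\alpha},\qquad\text{and}\qquad\kappa(\lambda s)/\nu\to0\ \text{ for each fixed }\lambda\ge1 .
\end{equation}
In particular, $\int_s^\infty\kappa(r)\,dr/r=o(\nu)$.

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems \ref{thm:thetachi} and \ref{thm:eos}]
\emph{The magnetization.} Let $x_*=\rho\hat\eps+(\rho^2\hat\eps^2+2\hat h)^{1/2}$. Then $P>0$ on $(0,x_*)$ and $P<0$ on $(x_*,\infty)$. Take $\eta$ small depending on $x$, and then $\sigma$ small. If $x>x_*$, then \eqref{eq:Minit} and Proposition \ref{prop:compare}(i) give $M_\beta(h)\le m$. If $0<x<x_*$, then Proposition \ref{prop:compare}(ii) with $\mu=P(x)\nu\eta^2/4$ gives $M_\beta(h)\ge m$. By \eqref{eq:AB},
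\begin{equation}\label{eq:eosweak}
M_\beta(h)=\sA\,\ell(\sigma^{-2})\Bigl(\sB\eps+\sqrt{\sB^2\eps^2+h}+o(\sigma)\Bigr).
\end{equation}
This gives the asymptotics of $\theta$. It also proves Theorem \ref{thm:eos}, except when $\eps<0$ and $h=o(\eps^2)$.

\emph{The lower bound on $\chi^f$.} For either sign of $\eps$ we have $M_\beta(h)-\theta(\beta)\le h\chi^f(\beta)$. Take $h=u\eps^2$ in \eqref{eq:eosweak}, and then let $u\downarrow0$. This gives
\[
\chi^f(\beta)\ge(1-o(1))\,\frac{\sA\,\ell(\eps^{-2})}{2\sB|\eps|}.
\]
By \eqref{eq:AB}, the right side is asymptotic to $1/(\rho|\eps|\sqrt{V_s})=\chi_s/(\rho\eta)$, where $s$ is the scale chosen for $h=0$.

\emph{The subcritical upper bound.} Let $\eps<0$ and $h=0$. Integrating $\dot\chi\le\chi^2$ from $s$ to $\infty$ and using \eqref{eq:chiinit},
\[
\frac1{\chi^f(\beta)}\ge\frac1{\chi(\beta,s)}-\beta t(s)=\frac\eta{\chi_s}\bigl(\rho+O(\eta)+o(1)\bigr).
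\]
As $\eta$ is arbitrarily small, this matches the lower bound. It also settles the remaining case of Theorem \ref{thm:eos}. Indeed, concavity gives $M_\beta(u\eps^2)/(u\eps^2)\le M_\beta(h)/h\le\chi^f(\beta)$ for $0<h\le u\eps^2$, and we let $u\downarrow0$.

\emph{The supercritical upper bound.} Let $\eps>0$ and $h=0$, so that $x_*=2\rho$. Fix $x\in(\rho,2\rho)$, and let $\mu=P(x)\nu\eta^2/4$ as above. We apply Proposition \ref{prop:compare}(ii) to $m$. Since $P(2x)<0$, we may also apply part (i) to $2m$. This gives
\[
m+\mu\le f(r)=M_{\beta,r}(h_r)\le M_{\beta,r}(2h_r)\le2m\qquad\text{for all }r\ge s .
\]
So Lemma \ref{lem:screen} applies along the whole line $h_r=\beta t(r)m$. Let $g(r)=q_{\beta,r}(h_r)$. By \eqref{eq:Mflow} and $\dot h_r=-m$,
\[
\dot g\le g^2+\E\Bigl[|K|^2e^{-h_r|K|}\bigl(C\kappa(r)(1+h_r|K|)+m-f\bigr)\Bigr].
\]
Use $m-f\le-\mu$, the inequality $y-\mu\le y^2/\mu$, and \eqref{eq:elem}. Since $f/h_r^2\preceq\chi_r^2/m\le\chi_r^2/\mu$, we obtain
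\[
\partial_rg\le\beta ag^2+\psi(r),\qquad\text{where}\quad\psi(r)=C\,\frac{\chi_r}r\Bigl(\frac{\kappa(r)}\mu\Bigr)^2 .
\]
By \eqref{eq:kappa} and dominated convergence, $\int_s^\infty\psi=o(\chi_s)$. The function $\tilde g(r)=g(r)+\int_r^\infty\psi$ satisfies $\partial_r\tilde g\le\beta a\tilde g^2$. So \eqref{eq:qinit} gives, for all $r\ge s$,
\[
\frac1{g(r)}\ge\frac1{\tilde g(s)}-\beta t(s)=\frac\eta{\chi_s}\bigl(x-\rho+O(\eta)+o(1)\bigr).
\]
In the monotone coupling, a finite cluster of the full model coincides with the cut-off cluster for all large $r$. Since $h_r\to0$, Fatou's lemma gives $\chi^f(\beta)\le\liminf_rg(r)$. Let $\sigma\to0$, then $\eta\to0$, and then $x\uparrow2\rho$. The resulting bound matches the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tail}]
We may pass to a sequence along which $\sB\eps\sqrt n\to x\in(-\infty,\infty]$. Suppose first that $x$ is finite, and put
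\[
G_n(u)=\frac{\sqrt n}{\sA\,\ell(n)}\,\P_\beta(|K|>un).
\]
By Theorem \ref{thm:eos}, for each $v>0$,
\[
\int_0^\infty e^{-vu}G_n(u)\,du=\frac{\sqrt n\,M_\beta(v/n)}{\sA\,\ell(n)\,v}\longrightarrow\frac{x+\sqrt{x^2+v}}v .
\]
Since $\sqrt{x^2+v}-|x|=\frac1{2\sqrt\pi}\int_0^\infty(1-e^{-vw})w^{-3/2}e^{-x^2w}\,dw$, the limit is the Laplace transform of
\[
2\max\{x,0\}+\frac1{2\sqrt\pi}\int_u^\infty w^{-3/2}e^{-x^2w}\,dw=\frac{\Psi(x\sqrt u)}{\sqrt u}.
\]
This function is continuous, and each $G_n$ is monotone. The continuity theorem for Laplace transforms \cite[Section XIII.1]{Fe} therefore gives $G_n(u)\to\Psi(x\sqrt u)/\sqrt u$ locally uniformly on $(0,\infty)$. Taking $u=1-1/n$ proves the claim, because $\ell(n)\sim\ell(\min\{n,\eps^{-2}\})$.

If $x=\infty$, choose $h$ with $nh\to\infty$ and $h=o(\eps^2)$. Then
\[
\theta(\beta)\le\P_\beta(|K|\ge n)\le\frac{M_\beta(h)}{1-e^{-nh}} .
\]
Both sides are asymptotic to $2\sA\sB\,\eps\,\ell(\eps^{-2})$. This is the claim, since $\Psi(y)\sim2y$ as $y\to\infty$.
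\end{proof}

\end{document}
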